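\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Cdb}{\mathbb{C}}
\newcommand{\Edb}{\mathbb{E}}
\newcommand{\Tdb}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\el}[1]{\Vert#1\Vert_{\mathrm{el}}}
\newcommand{\tnorm}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Noncommutative $L^1$-spaces and the Jones index]{Isomorphisms of noncommutative $L^1$-spaces and the Jones index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
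Let $M$ and $N$ be II$_1$ factors with separable preduals, and assume that the Banach space $L^1(M)$ is isomorphic to a complemented subspace of $L^1(N)$. We prove that for some $t>0$, the amplification $N^t$ contains $M$ or $M^{\op}$ as a subfactor of Jones index at least $t^2$. The converse holds as soon as the index is greater than $t^2$. We deduce that there is a II$_1$ factor $M$ which is completely determined by the isomorphism class of its predual: any factor $N$ such that $N_*$ is isomorphic to $M_*$ is $*$-isomorphic to $M$. For this factor, the spaces $L^1(M^t)$, $t>0$, are pairwise non-isomorphic, $L^1(M)$ is not isomorphic to its square, and the algebra of all bounded operators on $L^1(M)$ has a unital trace of norm one. The index inequality fails on $L^p$ for every $1<p<\infty$.
\end{abstract}

\maketitle

\noindent
{\it 2020 Mathematics Subject Classification:} Primary 46L51, secondary 46B03, 46L36, 46L37.

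\smallskip
\noindent
{\it Key words:} noncommutative $L^1$-spaces, isomorphisms, separating maps, Jones index.

\section{Introduction}

Let $M$ and $N$ be two factors. By a theorem of Kadison \cite{Kad}, their preduals $L^1(M)$ and $L^1(N)$ are isometric if and only if $N$ is $*$-isomorphic to $M$ or to the opposite algebra $M^{\op}$. Yeadon \cite{Ye} showed that in the semifinite case, every isometry between noncommutative $L^p$-spaces, $p\neq2$, is a weighted Jordan $*$-homomorphism. The same is true of separating, that is, disjointness preserving, maps \cite{LZ}. Arhancet, Kriegler, Le Merdy and Zadeh \cite{AKLZ} used this factorization to determine the isometric Fourier and Schur multipliers.

A basic problem is to decide how much of this rigidity survives when isometries are replaced by arbitrary isomorphisms. Some coarse information does. An infinite algebra and a finite one have non-isomorphic preduals \cite{HRS}, and so do a type III algebra and a semifinite one \cite{HS}. However, much information is usually lost. Haagerup, Rosenthal and Sukochev \cite{HRS} proved that the separable preduals of infinite dimensional hyperfinite semifinite algebras fall into thirteen classes, and that the injective III$_\lambda$ factors, $0<\lambda\leq1$, have isomorphic preduals. See \cite{HM,GHZ} for more on the hyperfinite type III case. At the level of the algebras, Pisier \cite{Pi} showed that the free group factors are isomorphic to $B(\ell^2)$ as Banach spaces. Such isomorphisms rest on Pe{\l}czy\'nski's decomposition method, which applies to spaces that are isomorphic to their squares.

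We show that for II$_1$ factors, the isomorphic structure of the predual retains an exact numerical invariant. Assume from now on that $M$ and $N$ are II$_1$ factors with separable preduals. Let $N^t$ be the amplification of $N$ by $t>0$. To any unital $*$-homomorphism or anti-$*$-homomorphism $\theta\colon M\to N^t$, we attach the ratio
$$
\rho(\theta)=\frac{[N^t:\theta(M)]}{t^2}\,\in(0,\infty],
$$
where the numerator is the Jones index \cite{Jo}. Write $X\subset_c Y$ if $X$ is isomorphic to a complemented subspace of $Y$. Our main result, Theorem \ref{Main}, is that
$$
\rho(\theta)>1\ \hbox{for some }\theta
\ \Longrightarrow\ L^1(M)\subset_c L^1(N)
\ \Longrightarrow\ \rho(\theta)\geq1\ \hbox{for some }\theta.
$$
In particular,
\begin{equation}\label{Formula}
\sup\bigl\{s^2\,:\,L^1(M^s)\subset_c L^1(N)\bigr\}=\sup_\theta\rho(\theta).
\end{equation}
No complete boundedness is assumed, and the norms of the isomorphisms are arbitrary. The point here is the bound on the index, since the mere existence of $\theta$ cannot distinguish a factor from its amplifications.

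Combining this with a construction of Popa and Vaes \cite{PV}, we obtain II$_1$ factors $M$ for which Kadison's theorem holds for isomorphisms:
\begin{itemize}
\item[(*)] {\it If $N$ is any factor such that the Banach spaces $N_*$ and $M_*$ are isomorphic, then $N$ is $*$-isomorphic to $M$.}
\end{itemize}
We also determine exactly when $L^1(M)$ contains a complemented copy of its square. To our knowledge, no II$_1$ factor satisfying (*) was known, and no infinite dimensional von Neumann algebra was known whose predual is not isomorphic to its square.

Section 2 contains background. In Section 3 we show that the functions $u\mapsto\tau(u^*R(u))$ on the unitary group of $M$, where $R$ is any bounded operator on $L^1(M)$, have a unique invariant mean $\omega_M(R)$. This is related to the projection of Christensen and Sinclair \cite{CS}, which concerns completely bounded maps, and to the Poisson boundaries of Das and Peterson \cite{DP}. Existence comes from a Liouville property, Lemma \ref{Liouville}. To the best of our recollection, a Liouville property of this kind, also proved by looking at the first letter of a long random word, underlies a solution of the Kadison--Ringrose cohomology problem announced by OpenAI in 2026. We give a full proof of this lemma and claim no priority for it.

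In Section 4 we prove that $\omega_M(ST)$ depends only on the correlations of $T$ with corners of separating maps. This plays the role of Kalton's representation of operators on $L^1(0,1)$ \cite{Kal}. In Section 5 we find that the Jones index measures the failure of the identity $\omega_M(ST)=\omega_N(TS)$, and we deduce the results stated above.

\section{Preliminaries on operators between $L^1$-spaces}

All II$_1$ factors have separable preduals, and $\tau$ denotes their normalized trace. Matrices over a factor carry the unnormalized trace $\Tr$. We let $U(M)$ be the unitary group of $M$. We refer to \cite{AP} for II$_1$ factors and to \cite{PX} for noncommutative $L^p$-spaces.

Let $\B(M,N)$ be the space of bounded operators $T\colon L^1(M)\to L^1(N)$, with norm $\norm{T}$. For $p=2,\infty$, let $\B_p(M,N)$ be the subspace of those which are also bounded from $L^p(M)$ into $L^p(N)$. By interpolation, $\B_\infty\subset\B_2$. For $T\in\B(M,N)$, we define $T^\dagger\colon N\to M$ by
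$$
\tau\bigl(T^\dagger(y)^*x\bigr)=\tau\bigl(y^*T(x)\bigr).
$$
This map has norm $\norm{T}$. If $T\in\B_\infty(M,N)$, then $T^\dagger$ extends to an element of $\B_\infty(N,M)$.

We will use the little Grothendieck inequality \cite{Ha}. It says that if $V$ is a bounded map from a von Neumann algebra into a Hilbert space, then there are states $f_1,f_2$ such that
\begin{equation}\label{GT}
\norm{V(y)}^2\leq\norm{V}^2\bigl(f_1(y^*y)+f_2(yy^*)\bigr).
\end{equation}
These states can be chosen normal if $V$ is weak$^*$-continuous.

\begin{lemma}\label{Cut}
Let $T\in\B(M,N)$. For a projection $f\in N$, set $T_f(x)=fT(x)f$.
\begin{itemize}
\item[(1)] The norm of $T-T_f\colon L^2(M)\to L^1(N)$ tends to $0$ when $\tau(f)\to1$.
\item[(2)] There are projections $f$, of trace arbitrarily close to $1$, such that $T_f\in\B_2(M,N)$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply (\ref{GT}) to $T^\dagger\colon N\to L^2(M)$ and dualize. We get $d\in L^2(N)^+$ and contractions $T_1,T_2\colon L^2(M)\to L^2(N)$ such that $T(x)=dT_1(x)+T_2(x)d$. The projections $f=\chi_{[0,L]}(d)$ give (2). Let $e$ be a projection and let $e'$ be the right support of $eT_2(x)$. Then $\tau(e')\leq\tau(e)$ and
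$$
\norm{eT(x)}_1\leq(\norm{ed}_2+\norm{e'd}_2)\norm{x}_2.
$$
A similar estimate holds for $T(x)e$, and (1) follows.
\end{proof}

A mean on $U(M)$ is a state $m$ of $\ell^\infty(U(M))$, and we write $m(\phi)=\int\phi\,dm$. By Lemma \ref{Cut}, the set of all $aT(x)b$, with $a,b,x$ contractions, is relatively weakly compact in $L^1(N)$. Hence expressions such as $\int T(xv)v^*dm(v)$ or $\int\alpha(u)T(ux)\,dm(u)$, with $\alpha$ bounded, make sense as weak integrals for $x\in M$. They define bounded operators on $L^1(M)$.

The letters $\mu,\nu$ denote finitely supported probability measures on $U(M)$. Given finitely many bounded Hilbert space valued functions on $U(M)$, Mazur's theorem provides measures $\mu$ whose integrals converge in norm to the integrals against $m$. We refer to this as letting $\mu\to m$.

Let $(e_{ab})_{1\leq a,b\leq n}$ be the matrix units of a unital copy of $M_n(\Cdb)$ in $M$. Let $w$ be uniformly distributed on an orthonormal basis of $M_n(\Cdb)$ consisting of unitaries. For any sesquilinear form $\beta$, we have
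\begin{equation}\label{Weyl}
\Edb\,\beta(w,w)=\frac1n\sum_{a,b}\beta(e_{ab},e_{ab}).
\end{equation}
Let $(u_i)$ and $(v_j)$ be finite families of unitaries, with probability weights $(\mu_i)$ and $(\nu_j)$. For any linear map $T$ on $M$, we consider the matrix
\begin{equation}\label{Dn}
D_n(T)=\bigl[\sqrt{\mu_i\nu_j}\;T(u_ie_{ab}v_j)\bigr]_{(i,a),(j,b)}.
\end{equation}
In particular, $D_n(T)$ is defined for any pair of measures $\mu,\nu$.

For a finite matrix $Y=[y_{ij}]$ over $N$, let $Y^t$ be the matrix with $y_{ij}$ in position $(j,i)$. We call $\norm{\sum y_{ij}y_{ij}^*}^{1/2}$ and $\norm{\sum y_{ij}^*y_{ij}}^{1/2}$ the row norm and the column norm of $Y$. We let $\tnorm{Y}$ be the maximum of these two numbers, $\norm{Y}$ and $\norm{Y^t}$.

\begin{lemma}\label{Four}
\
\begin{itemize}
\item[(1)] There is an absolute constant $K$ such that $|\Tr(Y^*D_n(T))|\leq K\norm{T}\,\tnorm{Y}$ for all $T\in\B(M,N)$.
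\item[(2)] If $y_{ij}=h_{ij}r_ic_j$, where the $r_i$ are rows over $N$, the $c_j$ are columns over $N$ and the $h_{ij}$ are scalars of modulus $\leq1$, then
$$
\norm{Y^t}\leq\Bigl\Vert\sum_ir_ir_i^*\Bigr\Vert^{1/2}\Bigl\Vert\sum_jc_j^*c_j\Bigr\Vert^{1/2}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
(1) The Khintchine inequality with two indices of Haagerup and Pisier \cite[Section 3]{HP} states that for any $x_{ij}\in L^1(N)$ and independent signs $\varepsilon_i,\varepsilon'_j$,
$$
\Bigl|\sum_{i,j}\tau(y_{ij}^*x_{ij})\Bigr|\leq K\,\tnorm{Y}\;\Edb\Bigl\Vert\sum_{i,j}\varepsilon_i\varepsilon'_jx_{ij}\Bigr\Vert_1.
$$
For the entries of $D_n(T)$, the random sum equals $T(XX')$, where $X=\sum\varepsilon_{ia}\sqrt{\mu_i}\,u_ie_{a1}$ and $X'=\sum\varepsilon'_{jb}\sqrt{\nu_j}\,e_{1b}v_j$. The result follows since $\Edb\norm{X}_2^2=\Edb\norm{X'}_2^2=1$.

(2) For vectors $\zeta_i,\zeta'_j$, apply the Cauchy--Schwarz inequality to $\sum_{i,j}h_{ij}(c_j\zeta_i\,|\,r_i^*\zeta'_j)$.
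\end{proof}

By an \emph{embedding from $M$ to $N$}, we mean a non-zero normal $*$-homomorphism or anti-$*$-homomorphism $\theta\colon M\to M_k(N)$, for some $k\geq1$. It extends to a separating map $L^1(M)\to L^1(M_k(N))$. If $t=\Tr\theta(1)$, then $\theta$ is a unital map into $\theta(1)M_k(N)\theta(1)=N^t$, so the ratio $\rho(\theta)$ is defined. We call $\theta$ irreducible if $\theta(M)'\cap N^t=\Cdb$. An \emph{elementary operator} associated with $\theta$ is a map
$$
A(x)=\xi^*\theta(x)\eta,\qquad\hbox{where }\ \xi,\eta\in M_{k,1}(N).
$$
It belongs to $\B_\infty(M,N)$. Let $\A(M,N)$ be the linear span of all elementary operators, and let $\A_+(M,N)$ be the span of those associated with $*$-homomorphisms.

The space $H=\theta(1)L^2(N)^k$ is a bimodule over $M$ (or $M^{\op}$) and $N$, and $\rho(\theta)$ is the quotient of its left dimension by its right dimension. The next lemma therefore restates standard facts on the tensor product and the conjugation of bimodules, see \cite{AP,Bi,PP}.

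\begin{lemma}\label{Bimod}
\
\begin{itemize}
\item[(1)] Embeddings can be composed after amplification, and $\rho$ is multiplicative. A product of elementary operators is elementary.
\item[(2)] Assume that $\rho(\theta)<\infty$. Then $\theta$ is a finite direct sum of irreducible embeddings. Moreover there is a conjugate embedding $\overline\theta$ from $N$ to $M$, irreducible if $\theta$ is, with $\rho(\overline\theta)=\rho(\theta)^{-1}$. If $A$ is associated with $\theta$, then $A^\dagger$ is associated with $\overline\theta$.
\item[(3)] The ratios of the embeddings from $M^s$ to $N$ are the numbers $s^{-2}\rho(\theta)$, where $\theta$ runs over the embeddings from $M$ to $N$.
\end{itemize}
\end{lemma}

\section{An invariant mean for bounded operators}

For $R\in\B(M,M)$, set $\phi_R(u)=\tau(u^*R(u))$. Let $\F\subset\ell^\infty(U(M))$ be the uniform closure of the space of these functions. It is stable under left and right translations.

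\begin{theorem}\label{Mean}
There is a mean $m=m_M$ on $U(M)$ which is left and right invariant on $\F$. Any mean which is left invariant on $\F$, or right invariant on $\F$, agrees with $m$ on $\F$. Set $\omega_M(R)=m(\phi_R)$. Then the following hold.
\begin{itemize}
\item[(1)] If $L(x)=axb$ with $a,b\in M$, then $\omega_M(RL)=\omega_M(LR)$. Moreover
$$
\int R(xv)v^*\,dm(v)=\Bigl(\int R(v)v^*\,dm(v)\Bigr)x,\qquad x\in M.
$$
\item[(2)] If $m'$ is any mean and $R'(x)=\int R(xv)v^*dm'(v)$, then $\omega_M(R')=\omega_M(R)$.
\item[(3)] Given finitely many $\phi\in\F$ and $\varepsilon>0$, there is a measure $\nu$ such that each of them satisfies $|\sum_v\nu(v)\phi(uv)-m(\phi)|\leq\varepsilon$ for all $u\in U(M)$.
\end{itemize}
\end{theorem}

Three lemmas will precede the proof. We fix a countable $\norm{\cdot}_2$-dense subgroup $G$ of $U(M)$ and a symmetric probability measure $\kappa$ whose support is $G$. Since $\kappa(1)>0$, in any unitary representation of $G$ the powers of $\kappa$ converge strongly to the projection onto the invariant vectors. We apply this to the conjugation action on $L^2(M)$ and to the diagonal left action on $L^2(M)\otimes\overline{L^2(M)}$. Since $M$ is a II$_1$ factor, we find that if $V$ has law $\kappa^{*n}$ and $a,b\in M$, then
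\begin{equation}\label{Mix}
\Edb\,\tau(VaV^*b)\longrightarrow\tau(a)\tau(b)\quad\hbox{and}\quad\Edb|\tau(Va)|^2\longrightarrow0,\qquad\hbox{when } n\to\infty.
\end{equation}

\begin{lemma}\label{Cross}
Let $V_1,\ldots,V_k$ be independent, with laws $\kappa^{*n_1},\ldots,\kappa^{*n_k}$. Let $\Pi$ be a product of traces of words in the $V_i$, the $V_i^*$ and fixed elements of $M$. Assume that for each $i$, the letters $V_i$ and $V_i^*$ either do not occur or occur exactly once each. Assume further that some pair $\{V_i,V_i^*\}$ is split between two traces, or that two pairs are interlaced in one trace. Then $\lim_{n_1}\cdots\lim_{n_k}\Edb\,\Pi=0$.
\end{lemma}

\begin{proof}
We may assume that $V_k$ occurs. Let $n_k\to\infty$. If the $k$-th pair is split, the limit is $0$ by (\ref{Mix}). Otherwise, (\ref{Mix}) replaces a factor $\tau(V_kaV_k^*b)$ by $\tau(a)\tau(b)$. Any pair interlaced with the $k$-th one becomes split. Two other interlaced pairs either remain interlaced, or one of them becomes split. So the new product satisfies the assumptions, and we conclude by induction.
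\end{proof}

\begin{lemma}\label{Liouville}
Let $T\in\B_2(M,M)$ be such that $T(x)=\sum_g\kappa(g)T(xg)g^*$ for all $x\in M$. Then $T(x)=T(1)x$ for all $x\in M$.
\end{lemma}

\begin{proof}
Set $a=T(1)$ and $h(g)=T(g)g^*-a$. By density, it suffices to show that $h=0$ on $G$. Along the right random walk with law $\kappa$, the function $h$ gives a bounded martingale in $L^2(M)$, with mean zero.

\smallskip
\noindent\underline{Step 1: random words.}
Let $k\geq1$. By martingale convergence, there is $l\geq1$ such that
\begin{equation}\label{First}
\Edb\norm{h(gg')-h(g)}_2^2\leq(2k)^{-2k}
\end{equation}
whenever $g,g'$ are independent, with laws $\kappa^{*l}$ and $\kappa^{*n}$, for any $n$. For $1\leq i\leq k$, let $g_i,g_{-i}$ have law $\kappa^{*l}$, let $V_i$ have law $\kappa^{*n_i}$ and let $z_i$ be uniform on $\Tdb$. All these variables are independent, and the $n_i$ will be chosen in Step 2. Set
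$$
W_i=z_i\,g_iV_ig_{-i}^*\qquad\hbox{and}\qquad W_{-i}=W_i^*.
$$
We compute norms in the finite von Neumann algebra $\mathcal M_k$ of bounded $M$-valued random variables.

Let $b$ be either $h$ or the constant function $1$. We define
$$
X_0^b=\frac1{2k}\sum_ib(g_i),\qquad
X_d^b=(2k)^{-d/2}\sum b(g_{i_1})W_{i_1}\cdots W_{i_d}\quad(d\geq1).
$$
Here the indices run over $\{\pm1,\ldots,\pm k\}$, and $|i_1|,\ldots,|i_d|$ are required to be distinct. Put $s=X_1^1=s^*$ and $\psi=X_1^h$. Integrating in the phases $z_i$, we see that $\norm{X_d^b}_2$ and $\norm{s}_{2d}$ are bounded independently of $k$. By independence, $\norm{X_0^h}_2\to0$ when $k\to\infty$.

Up to a phase, each word $W_{i_1}\cdots W_{i_d}$ above is of the form $g_{i_1}g'$, as in (\ref{First}). Hence for any fixed $d\geq0$,
\begin{equation}\label{Rule}
\norm{T(X_d^1)-aX_d^1-X_d^h}_2\longrightarrow0,\qquad\hbox{when } k\to\infty.
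\end{equation}

\smallskip
\noindent\underline{Step 2: a recursion.}
For $1\leq d<k$, we expand $X_d^bs$ into terms $b(g_{i_1})W_{i_1}\cdots W_{i_d}W_j$. Separating the terms for which $|j|$ is new and those for which $j=-i_d$, we get
$$
X_d^b\,s=X_{d+1}^b+\frac{k-d+1}{k}\,X_{d-1}^b+(2k)^{-(d+1)/2}Z,
$$
where $Z$ is a sum of at most $2d(2k)^d$ terms. The number of terms of $Z$ with a given index set $\{|i_1|,\ldots,|i_d|\}$ is bounded by a constant depending only on $d$.

Consider two terms of $Z$ with different index sets. They are orthogonal, unless they carry the same monomial in the $z_i$. In that case, each of them has its last index opposite to one of its first $d-1$ indices, these two cancelled indices have different moduli, and the other $d-1$ signed indices are the same up to order. Thus, in the trace which gives the inner product, every $V_i$ that occurs does so once, and so does $V_i^*$. Moreover the pairs with indices $|j|$ and $|i_d|$ are interlaced.

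Condition on the $g_{\pm i}$ and approximate the coefficients $b(g_i)$ by elements of $M$. By Lemma \ref{Cross}, all these inner products have iterated limit $0$. We may therefore choose $n_1,\ldots,n_k$ so that $\norm{Z}_2^2\leq C_dk^d$, for all $d<k$ and both choices of $b$, with $C_d$ independent of $k$. Consequently,
\begin{equation}\label{Rec}
\norm{X_d^b\,s-X_{d+1}^b-X_{d-1}^b}_2\longrightarrow0,\qquad\hbox{when } k\to\infty.
\end{equation}

\smallskip
\noindent\underline{Step 3: the Hilbert transform.}
Let $\mathcal M$ be the tracial ultraproduct of the $\mathcal M_k$ along a free ultrafilter. A sequence which is bounded in $L^q$, $q>1$, defines an element of $L^q(\mathcal M)$, whose $L^1$-norm is the limit of the $L^1$-norms. We keep the notation $X_d^b,s,\psi,a$ for the resulting elements.

Define polynomials by $U_{-1}=0$, $U_0=1$ and $xU_d=U_{d+1}+U_{d-1}$. By (\ref{Rec}), we have
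$$
X_d^1=U_d(s)\qquad\hbox{and}\qquad X_d^h=\psi\,U_{d-1}(s).
$$
Since $X_d^1$ has trace zero for $d\geq1$, the law of $s$ is the semicircle law $\sigma$ on $[-2,2]$. The linear map taking each $U_d$ to $U_{d-1}$ is $P\mapsto\check P$, where
$$
\check P(x)=\int\frac{P(x)-P(y)}{x-y}\,d\sigma(y).
$$
Since $T$ is bounded on $L^1$, (\ref{Rule}) yields
$$
\norm{aP(s)+\psi\check P(s)}_1\leq\norm{T}\int|P|\,d\sigma
$$
for all polynomials $P$, and hence for all $P\in C^1[-2,2]$.

Fix $y\in(-2,2)$ and $\delta>0$. Multiply on the right by the projection $\chi_{(\delta,\infty)}(|s-y|)$. Then let $P\geq0$ satisfy $\int P\,d\sigma=1$, with support shrinking to $y$. We obtain
$$
\norm{\psi\,(s-y)^{-1}\chi_{(\delta,\infty)}(|s-y|)}_1\leq\norm{T}.
$$
So the positive measure $\lambda$ on $[-2,2]$ given by $\int f\,d\lambda=\tau(|\psi|f(s))$ satisfies $\int|x-y|^{-1}d\lambda(x)\leq\norm{T}$. We integrate this over $y\in(-2,2)$. By Tonelli's theorem, $\lambda=0$. Thus $\psi=0$ in $L^1(\mathcal M)$.

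\smallskip
\noindent\underline{Step 4: conclusion.}
In $\mathcal M_k$, the element $\sqrt{2k}\,\psi$ is the sum of the $k$ independent symmetric variables $h(g_i)W_i+h(g_{-i})W_i^*$. Taking a Fourier coefficient in $z_i$, we see that each of them has $L^1$-norm at least $\Edb\norm{h(g_i)}_1$. By the martingale property, this is at least $\sum_g\kappa(g)\norm{h(g)}_1$. Since $L^1(M)$ has cotype $2$ (see \cite{PX}), it follows that
$$
\norm{\psi}_{L^1(\mathcal M_k)}\geq c\sum_g\kappa(g)\norm{h(g)}_1
$$
for an absolute constant $c>0$. By Step 3, $h=0$.
\end{proof}

The next lemma is a double limit property. It comes from the unboundedness of triangular truncation.

\begin{lemma}\label{Fubini}
Let $T\in\B(M,N)$, let $A\in\A_+(M,N)$, let $\alpha\colon U(M)\to N$ be bounded and set
$$
F(u,v)=\tau\bigl((\alpha(u)A(v))^*\,T(uv)\bigr).
$$
If $m$ is a mean which is left invariant on $\F$ and $m'$ is any mean, then
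$$
\int\Bigl(\int F(u,v)\,dm(v)\Bigr)dm'(u)=\int\Bigl(\int F(u,v)\,dm'(u)\Bigr)dm(v).
$$
\end{lemma}

\begin{proof}
Call the two sides $I_1$ and $I_2$. We may assume that $A(x)=\xi^*\theta(x)\eta$, and that $\xi$, $\eta$ and all $\alpha(u)$ are contractions. We have $F(u,\cdot)=\phi_{R_u}$, with $R_u(x)=A^\dagger(\alpha(u)^*T(ux))$. Hence $F(u,\cdot)$ and $\int F(u,\cdot)\,dm'(u)$ belong to $\F$. By invariance and (\ref{Weyl}), neither $I_1$ nor $I_2$ changes if we replace $F$ by
$$
F_n(u,v)=\Edb F(u,wv)=\frac1n\sum_{a,b}\tau\bigl((\alpha(u)A(e_{ab}v))^*\,T(ue_{ab}v)\bigr).
$$

Let $k\geq3$, $n=k^2$ and $\varepsilon>0$. Approximating $m'$ and $m$ alternately, we find measures $\mu_1,\nu_1,\ldots,\mu_k,\nu_k$ such that the integral $F_{ij}$ of $F_n$ against $\mu_i\otimes\nu_j$ is within $\varepsilon$ of $I_1$ if $i<j$, and within $\varepsilon$ of $I_2$ if $i>j$. We form $D_n(T)$ from the families indexed by the pairs $(i,u)$ and $(j,v)$, with weights $\mu_i(u)/k$ and $\nu_j(v)/k$.

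Set $h_{ij}=1/(j-i)$ for $i\neq j$, and $h_{ii}=0$. The matrix $[h_{ij}]$ has norm at most $\pi$. Let $Y$ have entries $h_{ij}\,r_{iua}\,c_{jvb}$, where
$$
r_{iua}=\sqrt{\mu_i(u)/n}\;\alpha(u)\xi^*\theta(e_{a1}),\qquad
c_{jvb}=\sqrt{\nu_j(v)/n}\;\theta(e_{1b}v)\eta.
$$
For fixed $i$ and $j$, we have
$$
\sum_{u,a}r^*_{iua}r_{iua}\leq1,\quad\sum_{u,a}r_{iua}r_{iua}^*\leq\frac1n,\quad
\sum_{v,b}c_{jvb}c_{jvb}^*\leq1,\quad\sum_{v,b}c_{jvb}^*c_{jvb}\leq\frac1n.
$$
Thus $\norm{Y}\leq\pi$, the row and column norms of $Y$ are at most $k/\sqrt n$, and $\norm{Y^t}\leq k/n$ by Lemma \ref{Four}(2). Therefore
$$
\Bigl|\frac1k\sum_{i,j}h_{ij}F_{ij}\Bigr|=|\Tr(Y^*D_n(T))|\leq\pi K\norm{T}.
$$
Letting $\varepsilon\to0$, we get $(\log k-1)|I_1-I_2|\leq\pi K\norm{T}$. Since $k$ is arbitrary, $I_1=I_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Mean}]
Fix a Banach limit and let $m(\phi)$ be its value on the sequence $\int\phi\,d\kappa^{*n}$. If $R\in\B_2(M,M)$, then Lemma \ref{Liouville} applies to $T(x)=\int R(xv)v^*dm(v)$. Hence
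$$
\int\phi_R(uv)\,dm(v)=\tau(u^*T(u))=\tau(T(1)),\qquad u\in U(M).
$$
By Lemma \ref{Cut}, these functions $\phi_R$ are dense in $\F$. So $m$ is left invariant on $\F$. The same construction for $M^{\op}$ gives a mean which is right invariant on $\F$.

We now apply Lemma \ref{Fubini} with $A$ the identity map and $\alpha(u)=u$, so that $F(u,v)=\phi_R(uv)$. It shows that any left invariant mean agrees on $\F$ with any right invariant one. This proves the first two assertions.

Invariance gives $\omega_M(RL)=\omega_M(LR)$ when $a,b$ are unitaries, hence for all $a,b$. In particular,
$$
\int\tau(bR(xv)v^*)\,dm(v)=\int\tau(xbR(v)v^*)\,dm(v),\qquad b\in M,
$$
which completes the proof of (1). Since $\phi_{R'}(u)=\int\phi_R(uv)\,dm'(v)$, part (2) is Lemma \ref{Fubini} for $M^{\op}$.

Finally let $\nu$ run over a net which converges weak$^*$ to $m$. The means span the dual of $\ell^\infty(U(M))$. So by Lemma \ref{Fubini}, the functions $\sum_v\nu(v)\phi(\cdot\,v)$ converge weakly to the constant $m(\phi)$, for all $\phi\in\F$. Mazur's theorem gives (3).
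\end{proof}

\begin{remark}\label{Canon}
We have $\omega_M(I)=1$ and $|\omega_M(R)|\leq\sup_u\norm{R(u)}_1\leq\norm{R}$. On $\B_2(M,M)$, the functional $\omega_M$ is the restriction of a state of $B(L^2(M))$. By uniqueness, $\omega$ is preserved by $*$-isomorphisms and by anti-$*$-isomorphisms.
\end{remark}

\section{Bounded operators and separating maps}

We keep the mean $m=m_M$ and we equip $\B_2(M,N)$ with the semi-inner product
$$
\langle T,T'\rangle=\int\tau\bigl(T'(u)^*T(u)\bigr)\,dm(u).
$$
Let $\norm{\cdot}_m$ be the associated seminorm. If $T'\in\B_\infty$, then the integrand belongs to $\F$ and $\langle T,T'\rangle=\omega_M(T'^\dagger T)$. We set
$$
\el{T}=\sup\bigl\{|\langle T,A\rangle|\,:\,A\in\A(M,N),\ \norm{A}_m\leq1\bigr\},
$$
and we define $\norm{T}_+\leq\el{T}$ likewise, using $\A_+(M,N)$. These are the norms of two orthogonal projections of $T$ in the Hilbert completion. In particular, there are $A_j\in\A(M,N)$ such that
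\begin{equation}\label{Proj}
\el{T-A_j}\longrightarrow0\qquad\hbox{and}\qquad\norm{A_j}_m\longrightarrow\el{T}.
\end{equation}
The same holds for $\A_+$ and $\norm{\cdot}_+$. Note that $\A(M,N)$, and hence $\el{\cdot}$, is unchanged if $N$ is replaced by $N^{\op}$.

\begin{theorem}\label{Inverse}
For any $T\in\B_2(M,N)$ and any $S\in\B(N,M)$, we have
$$
|\omega_M(ST)|\leq2\norm{S}\,\el{T}.
$$
\end{theorem}

We first treat completely positive maps, by the convexity argument which underlies Popa's intertwining technique (see \cite{AP}).

\begin{lemma}\label{CP}
Any completely positive $\Lambda\in\B_\infty(M,N)$ lies in the $\norm{\cdot}_m$-closure of $\A_+(M,N)$.
\end{lemma}

\begin{proof}
By the Stinespring construction, $\Lambda(x)=\xi^*\pi(x)\xi$ for a normal $*$-homomorphism $\pi\colon M\to B(\ell^2)\overline\otimes N$ and a bounded column $\xi=\pi(1)\xi$. The projections $q\leq\pi(1)$ of finite trace which commute with $\pi(M)$ form an increasing net. Let $z$ be its supremum. Each map $\xi^*\pi(\cdot)q\xi$ is elementary, and these maps converge to $\xi^*\pi(\cdot)z\xi$ in $L^2(N)$, uniformly on $U(M)$.

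Set $\xi_0=(\pi(1)-z)\xi$ and $\Lambda_0(x)=\xi_0^*\pi(x)\xi_0$. It remains to check that $\norm{\Lambda_0}_m=0$. Since $0\leq\Lambda_0\leq\Lambda$, we have $\Lambda_0\in\B_\infty$. Put $y_u=\pi(u)\xi_0\xi_0^*\pi(u)^*$. By invariance,
$$
\norm{\Lambda_0}_m^2=\int\norm{\Lambda_0(v^*u)}_2^2\,dm(u)=\int\Tr(y_vy_u)\,dm(u),\qquad v\in U(M).
$$
This remains true if $y_v$ is replaced by any element $y$ of the closed convex hull of the $y_v$ in $L^2(\Tr)$. Take $y$ of minimal norm. It commutes with $\pi(M)$ and is supported by $\pi(1)-z$. Its spectral projections $\chi_{(\varepsilon,\infty)}(y)$ have finite trace, so they vanish by the definition of $z$. Thus $y=0$.
\end{proof}

For $S\in\B(N,M)$ and $T\in\B_2(M,N)$, we define $S\star T\in\B_2(M,N)$ by
$$
(S\star T)(x)=\int S^\dagger(u)^*\,T(ux)\,dm(u).
$$
For $b\in N$, the function $u\mapsto\tau(S^\dagger(u)^*T(ux)b)$ belongs to $\F$. Hence by right invariance,
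\begin{equation}\label{Conv}
(S\star T)(y^*x)=\int S^\dagger(uy)^*\,T(ux)\,dm(u),
\end{equation}
first for unitary $y$ and then for all $x,y\in M$.

\begin{proposition}\label{Star}
Let $\Phi=S\star T$. The function $u\mapsto\norm{\Phi(u)}_2^2$ belongs to $\F$, and $\norm{\Phi}_m\leq\norm{S}\norm{T}_+$.
\end{proposition}

\begin{proof}
Let $A\in\A_+(M,N)$ and set $A_u(x)=S^\dagger(u)A(u^*x)$. Then $A_u\in\A_+(M,N)$ and $\norm{A_u}_m\leq\norm{S}\norm{A}_m$. By Lemma \ref{Fubini} and left invariance, we have $\langle\Phi,A\rangle=\int\langle T,A_u\rangle\,dm(u)$. Hence
\begin{equation}\label{Plus}
\norm{S\star T}_+\leq\norm{S}\norm{T}_+.
\end{equation}
To get the norm estimate, it thus suffices to show that $\Phi$ lies in the closure of $\A_+$.

We first reduce to the case when $\Phi\in\B_\infty$. Let $\varphi(c)=\int\tau(T(u)^*T(u)c)\,dm(u)$ for $c\in N$. By (\ref{Conv}) with $x=1$, we have
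$$
\norm{\Phi(y)b}_2^2\leq\norm{S}^2\norm{y}^2\varphi(bb^*),\qquad y\in M,\ b\in N.
$$
Let $d\in L^1(N)^+$ be the density of the normal part of $\varphi$. Then $|\Phi(y)|^2\leq\norm{S}^2\norm{y}^2d$. So with $f=\chi_{[0,L]}(d)$, the map $\Phi(\cdot)f=S\star(T(\cdot)f)$ belongs to $\B_\infty$. When $L\to\infty$, it converges to $\Phi$ in $L^2(N)$, uniformly on $U(M)$. This proves the first assertion, and we may assume that $\Phi\in\B_\infty$.

Let $\Psi\in\B_\infty(M,N)$ and set $\Lambda=\Phi^\dagger\star\Psi\in\B_\infty(M,N)$. By (\ref{Conv}), any map of the form $\Psi^\dagger\star\Psi$ is completely positive. So by polarization, Lemma \ref{CP} and (\ref{Plus}),
\begin{equation}\label{Lam}
\norm{\Lambda}_m=\norm{\Lambda}_+\leq\norm{\Phi^\dagger}\norm{\Psi}_+.
\end{equation}

Given measures $\mu$ and $\nu$, let $C=D_1(\Phi)$ and $D=D_1(\Psi)$, see (\ref{Dn}). By (\ref{Conv}), $C$ is a mean over $g$ of the product of the column $(\sqrt{\mu(u)}\,S^\dagger(gu^*)^*)_u$ with the row $(\sqrt{\nu(v)}\,T(gv))_v$. Hence $\norm{C}_1\leq c$, where $c=\norm{S}\sup_u\norm{T(u)}_2$. Let $\gamma>0$ and $P=\chi_{(\gamma,\infty)}(|C|)$. Then $\Tr P\leq c/\gamma$ and $\norm{C(1-P)}_2^2\leq c\gamma$. Therefore
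$$
|\Tr(C^*D)|\leq\sqrt{c\gamma}\,\norm{D}_2+\sqrt{c/\gamma}\,\norm{C^*D}_2.
$$

Let $\mu\to m$. Then $\norm{D}_2\to\norm{\Psi}_m$, and $C^*D$ tends to the matrix $[\sqrt{\nu(v')\nu(v)}\,\Lambda(v'^*v)]_{v',v}$. The trace of this matrix is $\langle\Psi,\Phi\rangle$. By Theorem \ref{Mean}(3), its $L^2$-norm is arbitrarily close to $\norm{\Lambda}_m$ for suitable $\nu$. Using (\ref{Lam}), we get
\begin{equation}\label{Low}
|\langle\Psi,\Phi\rangle|\leq\sqrt{c\gamma}\,\norm{\Psi}_m+\sqrt{c/\gamma}\,\norm{\Phi^\dagger}\norm{\Psi}_+.
\end{equation}

Choose a $\norm{\cdot}_m$-bounded sequence $A_j\in\A_+$ such that $\Psi_j=\Phi-A_j$ satisfies $\norm{\Psi_j}_+\to0$. Then $\langle\Psi_j,A_j\rangle\to0$. Since $\gamma$ is arbitrary in (\ref{Low}), we also have $\langle\Psi_j,\Phi\rangle\to0$. Thus $\norm{\Psi_j}_m\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Inverse}]
We may assume that $\norm{S}=1$. Fix $n\geq1$ and $A\in\A(M,N)$. Set $\gamma=n^{-1/2}$ and $T'=T-A$. Given measures $\mu$ and $\nu$, let $C=\frac1nD_n(S^\dagger)$.

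The family of all $\frac1n\sqrt{\mu(u)\nu(v)}\,ue_{ab}v$ has row and column norms equal to $\gamma$. By (\ref{GT}), the row and column norms of $C$ are therefore at most $\sqrt2\,\gamma$. By (\ref{Weyl}), $\norm{C}_2\leq\gamma$.

Let $P=\chi_{(\gamma,\infty)}(|C|)$ and $C_1=CP$. Then $\Tr P\leq1$ and $\norm{C-C_1}\leq\gamma$. Since $C_1C_1^*\leq CC^*$ and $C_1^*C_1\leq C^*C$, the row, column and $L^2$-norms of $C_1$ do not exceed those of $C$. Furthermore $C_1=CZC$, where $Z=|C|^{-2}PC^*$ has norm at most $1/\gamma$. Applying Lemma \ref{Four}(2) to the rows of $C$ and the columns of $ZC$, we get
$$
\norm{C_1^t}\leq2\gamma.
$$
Let $C_2$ be obtained by the same construction, with $C$ regarded as a matrix over $N^{\op}$. This exchanges $\norm{Y}$ with $\norm{Y^t}$, and the row norm with the column norm. Thus $\norm{(C-C_2)^t}\leq\gamma$ and $\norm{C_2}\leq2\gamma$. It follows that $C_0=C-C_1-C_2$ satisfies $\tnorm{C_0}\leq5\gamma$.

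We pair $C_0$ with $D_n(T)$ using Lemma \ref{Four}(1), and we pair $C_1+C_2$ with $D_n(A)+D_n(T')$. This gives
\begin{equation}\label{Split}
|\Tr(C^*D_n(T))|\leq5K\gamma\norm{T}+2\gamma\norm{D_n(A)}_2+\sum_{i=1}^2|\Tr(C_i^*D_n(T'))|.
\end{equation}

Let $\mu\to m$. By (\ref{Weyl}) and invariance, the left-hand side tends to $|\omega_M(ST)|$, and $\gamma\norm{D_n(A)}_2\to\norm{A}_m$. Next, since $\Tr P\leq 1$, we have $|\Tr(C_1^*D_n(T'))|\leq\norm{C^*D_n(T')}_2$. Put $\Phi=S\star T'$. By (\ref{Conv}), the entries of $C^*D_n(T')$ tend to $\sqrt{\nu(v')\nu(v)}\,\Phi(v'^*e_{b'b}v)$. Hence
$$
\norm{C^*D_n(T')}_2^2\longrightarrow n\sum_{v',v}\nu(v')\nu(v)\,\Edb\norm{\Phi(v'^*wv)}_2^2.
$$
By Theorem \ref{Mean}(3) and Proposition \ref{Star}, we may choose $\nu$ so that this limit is arbitrarily close to $n\norm{\Phi}_m^2$, which is at most $n\el{T'}^2$. The term with $C_2$ is treated in the same way over $N^{\op}$, and one measure $\nu$ serves for both terms. So (\ref{Split}) yields
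$$
|\omega_M(ST)|\leq\frac{5K\norm{T}}{\sqrt n}+2\norm{A}_m+2\sqrt n\,\el{T-A}.
$$
Take $A=A_j$ as in (\ref{Proj}), let $j\to\infty$, and then let $n\to\infty$.
\end{proof}

\section{Complemented preduals and the Jones index}

Here is the main result of the paper. Together with Lemma \ref{Bimod}(3), it gives (\ref{Formula}).

\begin{theorem}\label{Main}
Let $M$ and $N$ be II$_1$ factors with separable preduals. Consider the following assertions.
\begin{itemize}
\item[(i)] There is an embedding $\theta$ from $M$ to $N$ with $\rho(\theta)>1$.
\item[(ii)] The Banach space $L^1(M)$ is isomorphic to a complemented subspace of $L^1(N)$.
\item[(iii)] There is an embedding $\theta$ from $M$ to $N$ with $\rho(\theta)\geq1$.
\end{itemize}
Then $(i)\Rightarrow(ii)\Rightarrow(iii)$.
\end{theorem}

The index enters through the following computation.

\begin{lemma}\label{Cyclic}
Let $A$ be an elementary operator associated with an irreducible embedding $\theta$ from $M$ to $N$, with $\rho(\theta)<\infty$. Then
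$$
\omega_M(SA)=\rho(\theta)\,\omega_N(AS),\qquad S\in\B(N,M).
$$
\end{lemma}

\begin{proof}
Let $Q$ be a II$_1$ factor with trace $\tau$, let $q\in Q$ be a non-zero projection and let $P\subset qQq$ be an irreducible subfactor of finite index. Let $\iota\colon P\to Q$ be the inclusion. We claim that
\begin{equation}\label{Sub}
\omega_Q(\iota T)=\frac{\tau(q)^2}{[qQq:P]}\;\omega_P(T\iota),\qquad T\in\B(Q,P).
\end{equation}

Let $E(x)=E_P(qxq)$, where $E_P$ is the trace preserving conditional expectation. Set $T'(x)=\int T(xu)u^*dm_P(u)$. Then $\iota T'$ is the mean of the maps $\iota T(\cdot\,v)v^*$ over the unitaries $v=u\pm(1-q)$. So $\omega_Q(\iota T)=\omega_Q(\iota T')$, by Theorem \ref{Mean}(2).

By Theorem \ref{Mean}(1) for $P$, we have $T'(xy)=T'(x)y$ for all $y\in P$. Let $c\in Q$ be such that $\tau(T'(x))=\tau(cx)$ for all $x$. It follows that $T'(x)=E(cx)$. Moreover $\omega_P(T\iota)=\tau(cq)/\tau(q)$.

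By Theorem \ref{Mean}(1) for $Q$, there is $z\in Q$ such that $\int E(xv)v^*dm_Q(v)=zx$ for all $x\in Q$. We have $z=qz$, and $z$ commutes with $P$ because $E$ is a left $P$-module map. Hence $z=\lambda q$ for a scalar $\lambda$, and
$$
\omega_Q(\iota T)=\tau(zc)=\lambda\,\tau(q)\,\omega_P(T\iota).
$$
The same theorem, applied to $x\mapsto xq$, shows that $\int vqv^*dm_Q(v)$ is central, hence equal to $\tau(q)$. Let $(b_j)$ be a Pimsner--Popa basis of $qQq$ over $P$ \cite{PP}, so that
$$
\sum_jb_jE(b_j^*v)=qvq\qquad\hbox{and}\qquad\sum_jb_jb_j^*=[qQq:P]\,q.
$$
We multiply the first identity on the right by $v^*$ and integrate. This gives $\lambda[qQq:P]=\tau(q)$, which proves (\ref{Sub}).

Now let $Q=M_k(N)$ contain the range of $\theta$. Let $\iota_0\colon N\to Q$ be the inclusion of the upper left corner, and let $E_0\colon Q\to N$ be the compression to this corner. There is a map $L(y)=ayb$ on $Q$ such that $L\theta=\iota_0A$. We apply successively (\ref{Sub}) with $P=\theta(M)$ (and Remark \ref{Canon}), Theorem \ref{Mean}(1), and (\ref{Sub}) with $P=\iota_0(N)$. We obtain
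\begin{align*}
\omega_M(SA)=\omega_M(SE_0L\theta)&=k^2\rho(\theta)\,\omega_Q(\theta SE_0L)\\
&=k^2\rho(\theta)\,\omega_Q(\iota_0ASE_0)=\rho(\theta)\,\omega_N(AS).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
\

\noindent\underline{$(ii)\Rightarrow(iii)$:}
Let $T\in\B(M,N)$ and $S\in\B(N,M)$ be such that $ST=I$. Let $\varepsilon>0$. By Lemma \ref{Cut}, there is $T_0\in\B_2(M,N)$ such that $T-T_0\colon L^2(M)\to L^1(N)$ has norm at most $\varepsilon$. If $\varepsilon$ is small, then $\omega_M(ST_0)\neq0$. So by Theorem \ref{Inverse}, there exists an embedding from $M$ to $N$.

Assume that (iii) fails. If two embeddings satisfied $\rho(\theta)>\rho(\theta')$, then the ratios of the embeddings $\theta\,(\overline{\theta'}\theta)^j$ would tend to infinity, by Lemma \ref{Bimod}. Hence all embeddings from $M$ to $N$ have the same ratio $\rho<1$. By Lemmas \ref{Bimod}(2) and \ref{Cyclic}, any $A\in\A(M,N)$ then satisfies
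\begin{equation}\label{Both}
\omega_M(S'A)=\rho\,\omega_N(AS')\qquad\hbox{and}\qquad\omega_M(A^\dagger T')=\rho\,\omega_N(T'A^\dagger),
\end{equation}
for all $S'\in\B(N,M)$ and $T'\in\B(M,N)$.

Choose $A\in\A(M,N)$ with $\el{T_0-A}\leq\varepsilon$. Let $c>0$ be such that $cA^\dagger A\leq I$ on $L^2(M)$, and set
$$
B=(I-cA^\dagger A)^j\in\A(M,M).
$$
On $L^2(M)$, this is a positive contraction. We fix $j$ so large that $AB\colon L^2(M)\to L^2(N)$ has norm at most $\varepsilon$. Since $I-B$ is a polynomial in $A^\dagger A$ without constant term, (\ref{Both}) and Remark \ref{Canon} give
\begin{equation}\label{Kernel}
\omega_M(I-B)=\rho\,\omega_N\bigl(I-(I-cAA^\dagger)^j\bigr)\leq\rho.
\end{equation}

It also follows from (\ref{Both}) that $\omega_M(RB)=\omega_M(BR)$ for all $R\in\B(M,M)$. Hence $\langle T'B,A'\rangle=\langle T',A'B\rangle$ for all $T'\in\B_2(M,N)$ and $A'\in\A(M,N)$. Moreover $A'B\in\A(M,N)$ and
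$$
\norm{A'B}_m^2=\rho\,\omega_N(A'B^2A'^\dagger)\leq\rho\,\omega_N(A'A'^\dagger)=\norm{A'}_m^2.
$$
Thus $\el{T'B}\leq\el{T'}$. In particular,
$$
\el{T_0B}\leq\el{T_0-A}+\norm{AB}_m\leq2\varepsilon.
$$
Combining (\ref{Kernel}) and Theorem \ref{Inverse}, we arrive at
$$
1-\rho\leq\omega_M(STB)\leq|\omega_M(S(T-T_0)B)|+|\omega_M(ST_0B)|\leq5\norm{S}\varepsilon.
$$
This is a contradiction when $\varepsilon$ is small.

\smallskip
\noindent\underline{$(i)\Rightarrow(ii)$:}
Since $L^1(M^{\op})=L^1(M)$, we may assume that $\theta\colon M\to N^t$ is a $*$-homomorphism. Amplifying by $1/t$, we get a subfactor $P\simeq M^{1/t}$ of $N$ with $[N:P]>t^2$. Let $E\colon N\to P$ be the trace preserving conditional expectation.

The right $P$-module $L^2(N)$ has an orthonormal basis $(b_j)$ contained in $N$. This means that $E(b_i^*b_j)=\delta_{ij}p_j$ for some projections $p_j$, and it implies that $\sum_j\tau(p_j)=[N:P]$. Indeed, given a finite orthonormal family, $x\in N$ and $\delta>0$, set $y=x-\sum_jb_jE(b_j^*x)$ and $d=E(y^*y)$. If we append $y\,d^{-1/2}\chi_{(\delta,\infty)}(d)$ to the family, then $x$ is within $\sqrt\delta$ of the module that it spans. Iterating this gives the basis.

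We keep finitely many indices $j$, such that $\sum_j\tau(p_j)>t^2$. The map $(y_j)\mapsto\sum_jb_jy_j$ from $\bigoplus_jp_jL^1(P)$ into $L^1(N)$ has the bounded left inverse $x\mapsto(E(b_j^*x))_j$.

Let $X_n=L^1(M^{1/n})$. Cutting into blocks, we see that $L^1(M)$ is isomorphic to the direct sum of $n^2$ copies of $X_n$. Likewise, $p_jL^1(P)$ contains a complemented direct sum of $\lfloor n\tau(p_j)/t\rfloor\lfloor n/t\rfloor$ copies of $X_n$. For large $n$, these numbers add up to at least $n^2$.
\end{proof}

\begin{corollary}\label{Square}
Let $M$ be a II$_1$ factor with separable predual. The following are equivalent.
\begin{itemize}
\item[(i)] The space $L^1(M)\oplus L^1(M)$ is not isomorphic to a complemented subspace of $L^1(M)$.
\item[(ii)] Every embedding $\theta$ from $M$ to $M$ satisfies $\rho(\theta)=1$.
\item[(iii)] For all $s,t>0$, we have $L^1(M^s)\subset_cL^1(M^t)$ if and only if $s\leq t$.
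\end{itemize}
In this case, $\omega_M$ is a trace on the algebra of all bounded operators on $L^1(M)$.
\end{corollary}

\begin{proof}
By Theorem \ref{Main} and Lemma \ref{Bimod}, (ii) implies (iii). Since $L^1(M^2)\simeq L^1(M)^4$, (iii) implies (i). If (ii) fails, then a power of $\theta$ or of $\overline\theta$ has ratio greater than $4$. Hence $L^1(M^2)\subset_cL^1(M)$, and (i) fails.

Assume (ii). By Lemma \ref{Cyclic}, $\omega_M(SA)=\omega_M(AS)$ for all $S$ and all $A\in\A(M,M)$. Let $S,T\in\B_2(M,M)$, and approximate $T$ by $A_j$ and $S$ by $B_i$, as in (\ref{Proj}). By Theorem \ref{Inverse},
$$
\omega_M(ST)=\lim_j\lim_i\omega_M(A_jB_i)\qquad\hbox{and}\qquad\omega_M(TS)=\lim_i\lim_j\omega_M(A_jB_i).
$$
These limits agree, because both sequences are Cauchy for $\norm{\cdot}_m$, and $|\omega_M(AB)|\leq\norm{A}_m\norm{B}_m$ on $\A(M,M)$. For arbitrary $S$ and $T$, apply this to the operators $S_e$ and $T_f$ of Lemma \ref{Cut}(2). Let $\tau(e)\to1$ and then $\tau(f)\to1$, using Lemma \ref{Cut}(1) and Remark \ref{Canon}.
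\end{proof}

An embedding $M\to M^t$ is called trivial if $t$ is an integer and it is unitarily conjugate to $x\mapsto1\otimes x\in M_t(\Cdb)\otimes M$. Popa and Vaes \cite[Theorem D]{PV} constructed a II$_1$ factor $M_0$ such that every unital $*$-homomorphism $M_0\to M_0^t$ is trivial. It is the crossed product of a generalized Bernoulli action of a countable group $\Gamma_0\times\Gamma$, where $\Gamma$ is the free product of two copies of the infinite alternating group and $\Gamma_0$ is a subgroup of $\Gamma$. Like any group measure space factor, $M_0$ is $*$-isomorphic to its opposite.

\begin{corollary}\label{Super}
Let $s>0$ and $M=M_0^s$. If $N$ is any factor such that $N_*$ is isomorphic to $M_*$, then $N$ is $*$-isomorphic to $M$. The spaces $L^1(M_0^s)$, $s>0$, are pairwise non-isomorphic, and none of them is isomorphic to its square.
\end{corollary}

\begin{proof}
The two properties of $M_0$ recalled above pass to amplifications. So $M$ satisfies Corollary \ref{Square}(ii), which gives the last sentence.

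Assume that $N_*$ is isomorphic to $M_*$. Then $N$ is infinite dimensional and has separable predual. By the main theorem of \cite{HRS}, $N$ is finite, so it is a II$_1$ factor. Theorem \ref{Main} provides $\theta\colon M\to N^t$ and $\theta'\colon N\to M^{t'}$, both with ratio at least $1$. Since $M\simeq M^{\op}$, we may take them to be $*$-homomorphisms. Their composition is trivial. Hence both ratios are equal to $1$, and $\theta(M)\subset N^t$ identifies with the first inclusion of a chain
$$
1\otimes M\subset N^t\subset M_d(\Cdb)\otimes M.
$$
By the splitting theorem of Ge and Kadison \cite{GK}, $N^t=C\otimes M$ for a subalgebra $C$ of $M_d(\Cdb)$. As $N^t$ is a factor, $C\simeq M_k(\Cdb)$ for some $k$. Then $t^2=[N^t:\theta(M)]=k^2$. Thus $N^t\simeq M^t$, and hence $N\simeq M$.
\end{proof}

\begin{remark}
Suppose that $\theta\colon M\to N^t$ has ratio $1$ and that $t$ is rational. In the proof of $(i)\Rightarrow(ii)$, we may then take a finite basis for which all $\tau(p_j)$ are rational. For suitable $n$ the count of blocks is exact, so $L^1(M)\simeq L^1(N)$. The only case that our results leave undecided is when the largest ratio is $1$ and is attained only for irrational $t$.
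\end{remark}

\begin{remark}
The implication $(ii)\Rightarrow(iii)$ of Theorem \ref{Main} is false on $L^p$, for every $1<p<\infty$. Write $M_0=P\rtimes\Gamma$. For $E\subset\Gamma$, let $X_E$ be the space of elements of $L^p(M_0)$ with Fourier support in $E$. Let $E$ consist of the reduced words whose first letter lies in the first free factor of $\Gamma$. By the theorem of Mei and Ricard on free Hilbert transforms \cite{MR}, the natural projection onto $X_E$ is bounded.

If $a\neq1$ lies in the first free factor, then $a(\Gamma\setminus E)\subset E$. Hence $L^p(M_0)\subset_cX_E\oplus X_E$. On the other hand the sets $bE$, for $b$ in the second free factor, are pairwise disjoint. Consequently $L^p(M_0)^k\subset_cL^p(M_0)$ for all $k$. So $L^p(M_0^s)\subset_cL^p(M_0)$ for all $s>0$, whereas for $p=1$ this holds only when $s\leq1$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AP} {\sc C. Anantharaman and S. Popa}, {\it An introduction to II$_1$ factors}, book manuscript.
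\bibitem{AKLZ} {\sc C. Arhancet, C. Kriegler, C. Le Merdy and S. Zadeh}, {\it Separating Fourier and Schur multipliers}, J. Fourier Anal. Appl. 30 (2024).
\bibitem{Bi} {\sc D. Bisch}, {\it Bimodules, higher relative commutants and the fusion algebra associated to a subfactor}, Fields Inst. Commun. 13 (1997), 13--63.
\bibitem{CS} {\sc E. Christensen and A. M. Sinclair}, {\it Module mappings into von Neumann algebras and injectivity}, Proc. London Math. Soc. (3) 71 (1995), 618--640.
\bibitem{DP} {\sc S. Das and J. Peterson}, {\it Poisson boundaries of II$_1$ factors}, Compos. Math. 158 (2022), 1746--1776.
\bibitem{GHZ} {\sc C. Gao, J. Huang and Y. Zhu}, {\it Banach isomorphism between separable $L_p$-spaces, $1\leq p\neq2<\infty$, associated with hyperfinite type III von Neumann algebras}, Preprint 2026, arXiv:2611.13507.
\bibitem{GK} {\sc L. Ge and R. Kadison}, {\it On tensor products of von Neumann algebras}, Invent. Math. 123 (1996), 453--466.
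\bibitem{Ha} {\sc U. Haagerup}, {\it The Grothendieck inequality for bilinear forms on $C^*$-algebras}, Adv. Math. 56 (1985), 93--116.
\bibitem{HM} {\sc U. Haagerup and M. Musat}, {\it Classification of hyperfinite factors up to completely bounded isomorphism of their preduals}, J. Reine Angew. Math. 630 (2009), 141--176.
\bibitem{HP} {\sc U. Haagerup and G. Pisier}, {\it Bounded linear operators between $C^*$-algebras}, Duke Math. J. 71 (1993), 889--925.
\bibitem{HRS} {\sc U. Haagerup, H. P. Rosenthal and F. A. Sukochev}, {\it Banach embedding properties of non-commutative $L^p$-spaces}, Mem. Amer. Math. Soc. 163 (2003), no. 776.
\bibitem{HS} {\sc J. Huang and F. Sukochev}, {\it $L_p$-spaces associated with type III and semifinite von Neumann algebras are not isomorphic}, Preprint 2026, arXiv:2610.11055.
\bibitem{Jo} {\sc V. F. R. Jones}, {\it Index for subfactors}, Invent. Math. 72 (1983), 1--25.
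\bibitem{Kad} {\sc R. V. Kadison}, {\it Isometries of operator algebras}, Ann. of Math. (2) 54 (1951), 325--338.
\bibitem{Kal} {\sc N. J. Kalton}, {\it The endomorphisms of $L_p$ $(0\leq p\leq1)$}, Indiana Univ. Math. J. 27 (1978), 353--381.
\bibitem{LZ} {\sc C. Le Merdy and S. Zadeh}, {\it $\ell^1$-contractive maps on noncommutative $L^p$-spaces}, J. Operator Theory 85 (2021), 417--442.
\bibitem{MR} {\sc T. Mei and \'E. Ricard}, {\it Free Hilbert transforms}, Duke Math. J. 166 (2017), 2153--2182.
\bibitem{PP} {\sc M. Pimsner and S. Popa}, {\it Entropy and index for subfactors}, Ann. Sci. \'Ecole Norm. Sup. (4) 19 (1986), 57--106.
\bibitem{Pi} {\sc G. Pisier}, {\it Seemingly injective von Neumann algebras}, Math. Scand. 127 (2021).
\bibitem{PX} {\sc G. Pisier and Q. Xu}, {\it Non-commutative $L^p$-spaces}, Handbook of the geometry of Banach spaces, Vol. 2, pp. 1459--1517, North-Holland, Amsterdam, 2003.
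\bibitem{PV} {\sc S. Popa and S. Vaes}, {\it W$^*$-rigidity paradigms for embeddings of II$_1$ factors}, Comm. Math. Phys. 395 (2022), 907--961, arXiv:2102.01664.
\bibitem{Ye} {\sc F. J. Yeadon}, {\it Isometries of non-commutative $L^p$-spaces}, Math. Proc. Cambridge Philos. Soc. 90 (1981), 41--50.
\end{thebibliography}

\end{document}
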